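\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=.9in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Mean-Field Limit of Stochastic Point Charges]{The Mean-Field Limit of Three-Dimensional Point Charges with Multiplicative Noise}
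\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is a long-standing problem to derive the Vlasov--Poisson equation from Newton's equations with the exact three-dimensional Coulomb or gravitational force. Following the program of Flandoli, Gubinelli, and Priola \cite{FGP} and Rosenzweig \cite{R} for point vortices, we perturb the particle system by a smooth noise of transport type, common to all particles. The noise can be taken Hamiltonian and driven by five Brownian motions. For every positive noise strength, we prove that the empirical measure converges almost surely, on every bounded time interval, to the global solution of a collisionless stochastic Vlasov--Poisson equation. There is no cutoff and the force may have either sign. The initial configurations may be deterministic, subject to a discrete density bound and a very weak separation condition. If the strength vanishes no faster than a small power of $1/N$, the limit is the classical Vlasov--Poisson equation. Without noise, the same statement is false.
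\end{abstract}

\maketitle

\section{Introduction}
\subsection{Point charges}
Flandoli, Gubinelli, and Priola \cite{FGP} discovered that a smooth random advection, shared by all particles, prevents the collapse of point vortices. Rosenzweig \cite{R} then proved that their system has the stochastic Euler equation as its mean-field limit, and Nguyen, Rosenzweig, and Serfaty \cite{NRS} extended this to Riesz interactions. In these limit theorems the noise is an additional difficulty, since the limit also holds without it. We ask whether smooth transport noise can produce a mean-field limit that is otherwise unavailable. The natural test is the second-order system
\begin{equation}\label{eq:N}
\begin{cases}
\displaystyle dx_i = v_i\,dt+\sigma\sum_{k=1}^m \sM_kv_i\circ dW^k\\[2mm]
\displaystyle dv_i=\frac1N\sum_{j\ne i}K(x_i-x_j)\,dt
\end{cases}
\qquad i\in\{1,\ldots,N\},
\end{equation}
where $z_i=(x_i,v_i)\in\R^3\times\R^3$ and $K(x)=\pm x/|x|^3$. Here $\sigma\ge0$, the $\sM_k$ are constant $3\times3$ matrices, and the $W^k$ are independent real Brownian motions, whose number does not depend on $N$.

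As in \cite{FGP,R}, the noise is advection of phase space by smooth divergence-free vector fields, here $(\sM_kv,0)$. For symmetric $\sM_k$ the system is Hamiltonian, with a fluctuating inverse mass tensor. It is then the classical counterpart of the Schr\"odinger equation with white noise dispersion \cite{dBD}. One expects the empirical measure $\mu_N\coloneqq\frac1N\sum_i\delta_{z_i}$ to approach a solution of the \emph{stochastic Vlasov equation}
\begin{equation}\label{eq:V}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+E_f\cdot\nabla_vf+\sigma\sum_{k=1}^m\sM_kv\cdot\nabla_xf\circ\dot W^k=0\\
E_f=K\ast\rho_f,\qquad \rho_f=\int_{\R^3} f\,dv.
\end{cases}
\end{equation}
This equation has no diffusion. Its solutions are rearrangements of their initial data.

For $\sigma=0$, the convergence of $\mu_N$ is a well-known open problem. Hauray and Jabin \cite{HJ07,HJ15} proved it for forces of size $|x|^{-\alpha}$ with $\alpha<1$, including for deterministic data with a discrete density bound and a lower bound on the interparticle distances. The Coulomb force has been treated with an $N$-dependent cutoff \cite{LaP,FP} and for monokinetic data \cite{S}. For random initial data, the duality method of Bresch, Duerinckx, and Jabin \cite{BDJ} covers locally square-integrable forces. It has recently been developed further by Nam and Nguyen \cite{NN} and by Duerinckx and Jabin \cite{DJ}, who reach the Coulomb force in two dimensions.

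When each particle is given its own Brownian motion, the limit is the Vlasov--Poisson--Fokker--Planck equation. For this problem see Bresch, Jabin, and Soler \cite{BJS} and, in three dimensions, Feng and Wang \cite{FW} and Jiang and Wu \cite{JW}. A common noise supplies neither independence nor an elliptic term in the limit. For common noise, Coghi and Flandoli \cite{CF} treated Lipschitz interactions, and Delarue, Flandoli, and Vincenzi \cite{DFV} showed that it prevents the collapse of a fixed number of one-dimensional point charges.

\subsection{Main results}
We allow any odd kernel $K\in C^1(\R^3\setminus\{0\};\R^3)$ such that
\begin{equation}\label{eq:K}
|K(x)|+|x||\nabla K(x)|\le C_K|x|^{-2}.
\end{equation}
On the noise we impose the nondegeneracy condition
\begin{equation}\label{eq:ND}
\tr\sa(u)>2\lambda_{\max}(\sa(u))\quad\text{for all }u\ne0,\qquad\text{where}\quad \sa(u)\coloneqq\sum_{k=1}^m\sM_ku\otimes\sM_ku
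\end{equation}
and $\lambda_{\max}$ is the largest eigenvalue. This is an open condition. It holds if $\sM_1,\ldots,\sM_5$ is an orthonormal basis of the trace-free symmetric matrices, since then $\sa(u)=\frac12|u|^2I+\frac16u\otimes u$.

Fix $0<\kappa\le10^{-3}$ and put $h_N\coloneqq N^{-1/6+\kappa}$. We call a sequence of deterministic initial configurations \emph{admissible} if there is a constant $C_0$ such that, for all large $N$,
\begin{equation}\label{eq:adm}
\max_i|z_i^0|\le C_0,\qquad \sup_{z\in\R^6}\mu_N^0\big(B(z,h_N)\big)\le C_0h_N^6,\qquad \min_{i\ne j}|x_i^0-x_j^0|\ge e^{-N^\kappa}.
\end{equation}
The second condition says that $\mu_N^0$ has bounded density at a scale slightly above the typical spacing $N^{-1/6}$ in phase space. Below that scale, only the third condition constrains the particles. We write $\cW_1$ for the Wasserstein distance of order one. Bounded solutions of \eqref{eq:V} are defined in Section \ref{ssec:V}.

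\begin{thm}[Main result]\label{thm:main}
Assume \eqref{eq:K} and \eqref{eq:ND}. Let $\sigma\ge0$, and let $f$ be a bounded solution of \eqref{eq:V} on $[0,T]$ whose initial datum $f^0$ is a bounded, compactly supported probability density. Let $\mu_N$ be the empirical measure of \eqref{eq:N} with noise strength $\sigma_N\ge N^{-\kappa}$ and admissible initial data. Suppose that
\[
\ep_N\coloneqq\cW_1(\mu_N^0,f^0)+|\sigma_N-\sigma|+h_N\xrightarrow[N\to\infty]{}0 .
\]
Then, for every $\theta<1$, almost surely,
\begin{equation}\label{eq:main}
\sup_{0\le t\le T}\cW_1\big(\mu_N(t),f(t)\big)\le\ep_N^{\theta}\qquad\text{for all sufficiently large }N.
\end{equation}
\end{thm}

The time $T$ is arbitrary. For $\sigma=0$ and $K=\pm x/|x|^3$, global solutions are provided by \cite{Pf,LiP}, so Theorem \ref{thm:main} derives the classical Vlasov--Poisson equation in the limit of vanishing noise. For $\sigma>0$, we have the following.

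\begin{thm}[Well-posedness]\label{thm:GWP}
Assume \eqref{eq:K} and \eqref{eq:ND}, and let $\sigma>0$.
\begin{enumerate}[(i)]
\item For every initial configuration with distinct positions, \eqref{eq:N} has a unique global strong solution, and almost surely no collision occurs.
\item For every bounded, compactly supported probability density $f^0$, equation \eqref{eq:V} almost surely has a unique bounded solution on every interval $[0,T]$.
\end{enumerate}
\end{thm}

\begin{cor}[Independent initial data]\label{cor:iid}
Let $\sigma_N=\sigma>0$, and let $z_1^0,z_2^0,\ldots$ be independent samples of $f^0$, independent of the noise. Then, for all $T,\varepsilon>0$, almost surely $\sup_{t\le T}\cW_1(\mu_N(t),f(t))\le N^{-1/6+\varepsilon}$ for all large $N$.
\end{cor}

The exponent $1/6$ is optimal, since a measure with $N$ atoms is at distance at least $cN^{-1/6}$ from a bounded density on $\R^6$. Our last result shows that the convergence in Theorem \ref{thm:main} is caused by the noise.

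\begin{prop}[Failure without noise]\label{prop:fail}
Let $K=\pm x/|x|^3$ and $\sigma_N=\sigma=0$. There are a bounded, compactly supported probability density $f^0$, admissible initial data along a sequence $N\to\infty$, and times $t_N\to0$ such that $\cW_1(\mu_N^0,f^0)\to0$, the total energy converges to that of $f^0$, and
\[
\liminf_{N\to\infty}\cW_1\big(\mu_N(t_N),f(t_N)\big)\ge1.
\]
\end{prop}

\begin{remark}
We do not solve the noiseless problem with independent initial data. Our proof uses that the noise acts on positions and depends on velocities. It does not cover a noise acting only through the force, as in \cite{DFV}. We have not optimized the bound on $\kappa$.
\end{remark}

\subsection{Road map of proofs}
The modulated energy used in \cite{R} has no known analogue for Vlasov equations outside the monokinetic case. We work with trajectories instead. As in \cite{HJ07,HJ15}, we compare the particles in the supremum norm with the solution $g$ of \eqref{eq:V} issued from a smeared empirical measure, and we average the short-range force in time. Two new estimates make this possible at the Coulomb singularity.

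The first concerns pairs with different velocities. Their relative position $r$ and relative velocity $u$ satisfy
\[
dr=u\,dt+\sigma\sum_k\sM_ku\,dW^k .
\]
Although the noise is smooth and common, $r$ diffuses with diffusivity of order $\sigma^2|u|^2$, which does not degenerate as $r\to0$. We apply It\^o's formula to superharmonic functions of $r$, a device which Coghi and Maurelli \cite{CM} used for spatially rough noise. This gives a Hardy inequality for $\int|u|^2|r|^{-2}dt$, valid whatever the forces are (Lemma \ref{lem:Hardy}). A sharper version, summed over all neighbors of a particle, shows that the time average of $\frac1N\sum_j|\nabla K(x_i-x_j)|$, suitably truncated, is $O(\ln N)$ for every $i$ (Proposition \ref{prop:occ}). This is the size it would have for a bounded density.

The second concerns pairs that are close in phase space. A smooth noise moves such pairs almost identically, and we have no bound on the force between them. We use only that this force is antisymmetric. A Lipschitz map of configuration space, taken from convex clustering \cite{HJBV}, moves each particle very little and is unaffected by antisymmetric forces of short range. It shows that such forces have a small net effect, however large they are (Proposition \ref{prop:short}).

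Finally, the force reaches the position only after an integration in time. A Lipschitz constant of order $\ln N$ therefore amplifies errors by $N^{o(1)}$ rather than by a power of $N$ (Lemma \ref{lem:Vol}). This observation is adapted from Lazarovici and Pickl \cite{LaP}.

\subsection{Organization of article}
Section \ref{sec:pre} contains kernel estimates, the Volterra inequality, and the pathwise theory of \eqref{eq:V}. Section \ref{sec:two} proves the Hardy inequality and Theorem \ref{thm:GWP}. The two key propositions are proved in Section \ref{sec:key}, and Theorem \ref{thm:main} and Corollary \ref{cor:iid} in Section \ref{sec:MR}. Appendix \ref{app} proves Proposition \ref{prop:fail}.

\section{Preliminaries}\label{sec:pre}
\subsection{Basic Notation}
We write $a\lesssim b$ if $a\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. Constants $c,C>0$ never depend on $N$. We set
\[
B_t\coloneqq\sum_k\sM_kW_t^k,\qquad A_t\coloneqq tI+\sigma B_t,
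\]
and write $[A]$ for the H\"older seminorm of exponent $2/5$ on $[0,T]$, which is almost surely finite. Velocities have finite variation, so the It\^o and Stratonovich integrals in \eqref{eq:N} agree.

A curve $z=(x,v)$ is \emph{driven by the force} $F$ if
\begin{equation}\label{eq:w}
w(t)\coloneqq\big(x(t)-A_tv(t),\,v(t)\big)\qquad\text{satisfies}\qquad\dot w=(-A_tF,\,F).
\end{equation}
Equivalently, for all $s,t$,
\begin{equation}\label{eq:Duh}
x(t)=x(s)+(A_t-A_s)v(s)+\int_s^t(A_t-A_{t'})F(t')\,dt',\qquad v(t)=v(s)+\int_s^tF(t')\,dt'.
\end{equation}
For adapted $F$ this is the same as $dx=v\,dt+\sigma\,dB\,v$, $dv=F\,dt$, by integration by parts. In particular, \eqref{eq:N} is a random ordinary differential equation in the variables $w_i$.

We shall use the exponential inequality for a continuous local martingale $\cM$ started at zero:
\begin{equation}\label{eq:exp}
\P\Big(\sup_t\big(\cM_t-\tfrac\vartheta2\langle\cM\rangle_t\big)>\lambda\Big)\le e^{-\vartheta\lambda}\qquad\forall\,\vartheta,\lambda>0.
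\end{equation}

\subsection{Kernel Estimates}
For $0<\ell\le1/2$, define $k_\ell(x)\coloneqq|x|^{-2}(|x|+\ell)^{-1}$.

\begin{lemma}\label{lem:ker}
For $x,y\ne0$ and every probability density $\rho$ on $\R^3$,
\begin{align}
&|K(x)|\lesssim(|x|+\ell)k_\ell(x),\qquad|K(x)-K(y)|\lesssim(|x-y|+\ell)\big(k_\ell(x)+k_\ell(y)\big),\label{eq:ker}\\
&\|k_\ell\ast\rho\|_{L^\infty}\lesssim1+\|\rho\|_{L^\infty}|\ln\ell|,\qquad\|K\ast\rho\|_{L^\infty}\lesssim\|\rho\|_{L^\infty}^{2/3}.\label{eq:conv}
\end{align}
\end{lemma}
\begin{proof}
The first bound restates \eqref{eq:K}. For the second, assume $|x|\le|y|$. If $|x|\le2|x-y|+\ell$, use $|K(x)-K(y)|\lesssim|x|^{-2}=(|x|+\ell)k_\ell(x)$. Otherwise the mean value theorem gives the bound $C|x-y||x|^{-3}\lesssim|x-y|k_\ell(x)$. For \eqref{eq:conv}, split the integrals at the radii $1$ and $\|\rho\|_{L^\infty}^{-1/3}$, respectively.
\end{proof}

\subsection{A Volterra Inequality}
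\begin{lemma}\label{lem:Vol}
Given $\Gamma,T>0$, the following holds for all sufficiently large $\Lambda$. Let $\tau\le T$ and $b>0$. Let $y_\iota,G_\iota,L_\iota$ be nonnegative functions on $[0,\tau]$, indexed by an arbitrary set, with the $y_\iota$ uniformly bounded. Suppose that
\[
y_\iota(t)\le b+\Gamma\int_0^t(t-s)^{2/5}G_\iota(s)\,ds,\qquad G_\iota\le L_\iota\Big(b+\sup_{\iota'}y_{\iota'}\Big),\qquad\int_JL_\iota\le\Gamma(\Lambda|J|+1)
\]
for every interval $J\subset[0,\tau]$. Then $y_\iota(t)+\int_0^tG_\iota\le be^{\Lambda^{4/5}}$ for all $\iota$ and $t\le\tau$.
\end{lemma}
\begin{proof}
Let $\lambda=\Lambda^{3/4}$ and $Y=\sup_{\iota,t}e^{-\lambda t}(b+y_\iota(t))$. Cutting $[0,t]$ into intervals of length at most $1/\lambda$, we find
\[
\int_0^t(t-s)^{2/5}e^{-\lambda(t-s)}L_\iota(s)\,ds\le\sum_{p\ge0}\Big(\frac{p+1}\lambda\Big)^{2/5}e^{-p}\,\frac{2\Gamma\Lambda}\lambda\lesssim\Lambda^{-1/20}.
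\]
Thus $Y\le2b+Y/2$ for large $\Lambda$. It follows that $y_\iota+\int_0^tG_\iota\lesssim\Lambda e^{\lambda T}b$, which gives the claim.
\end{proof}

By \eqref{eq:Duh}, we will apply the lemma with $y$ a difference of positions and $G$ a difference of forces. The integral of $G$ then controls the difference of velocities.

\subsection{Stochastic Vlasov equation}\label{ssec:V}
This subsection is pathwise. Let $A$ be any continuous matrix-valued path with $A_0=0$, and let $f^0$ be a bounded, compactly supported probability density.

\begin{mydef}[Bounded solution]
A \emph{bounded solution} on $[0,T]$ is a family of probability densities $f(t)$, uniformly bounded and supported in a fixed ball, such that $f(t)=Z_t\#f^0$. Here $Z_t(z)=(X_t(z),V_t(z))$ is the curve starting from $z$ and driven by the force $E_f(t,X_t(z))$.
\end{mydef}

By Lemma \ref{lem:ker}, $E_f$ is bounded and log-Lipschitz. In the variables $w=(y,v)$, the characteristics follow the vector field $(-A_tE_f,E_f)(t,y+A_tv)$, which is divergence-free. Hence $Z_t$ is well-defined and preserves Lebesgue measure, and $\|f(t)\|_{L^\infty}=\|f^0\|_{L^\infty}$. For $A_t=tI+\sigma B_t$, It\^o's formula shows that $f$ satisfies \eqref{eq:V} in the sense of distributions.

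\begin{lemma}[Local theory]\label{lem:loc}
There is a unique maximal bounded solution, defined on an interval $[0,T^*)$. If $T^*<\infty$, its velocity support is unbounded as $t\uparrow T^*$. Its restriction to $[0,t]$ is a measurable function of $A|_{[0,t]}$.
\end{lemma}
\begin{proof}
The classical argument for $A_t=tI$ applies in the variables $w$. Mollifying $K$ at scale $\varepsilon$ gives a bounded Lipschitz kernel, for which Picard iteration provides a global solution. By \eqref{eq:conv}, the radius $P$ of its velocity support obeys $\dot P\lesssim P^2$. The approximations are therefore uniformly bounded for a time depending only on $P(0)$ and $\|f^0\|_{L^\infty}$.

Consider two solutions with parameters $\varepsilon,\varepsilon'\ge0$, and let $D(t)$ be the supremum over $\supp f^0$ of the distance between their characteristics. Lemma \ref{lem:ker} with $\ell=D+\varepsilon+\varepsilon'$ gives $D(t)\lesssim\int_0^t\ell|\ln\ell|\,ds$ as long as $\ell\le1/2$. Osgood's lemma yields convergence as $\varepsilon\to0$ and uniqueness. The remaining assertions follow from the construction.
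\end{proof}

The next lemma is a variant of the stability estimate of Loeper \cite{Lo}.

\begin{lemma}[Stability]\label{lem:stab}
Let $f,f'$ be bounded solutions on $[0,\tau]\subset[0,T]$ for the paths $A,A'$. Suppose that $[A]$, the suprema of $f$ and $f'$, and the radii of their velocity supports are at most $\Gamma$. If $\cW_1(f(0),f'(0))+\|A-A'\|_{L^\infty}\le\ep$, where $\ep$ is sufficiently small in terms of $\Gamma$ and $T$, then for $t\le\tau$,
\[
\cW_1(f(t),f'(t))\lesssim\ep\,e^{|\ln\ep|^{4/5}},\qquad\|E_f(t)-E_{f'}(t)\|_{L^\infty}\lesssim\cW_1(f(t),f'(t))^{1/4}.
\]
\end{lemma}
\begin{proof}
Let $\pi$ be an optimal coupling of the initial data, and put
\[
y(t)=\int|X_t(z)-X_t'(z')|\,d\pi,\qquad G(t)=\int|E_f(t,X_t(z))-E_{f'}(t,X_t'(z'))|\,d\pi.
\]
Write both fields as integrals against $\pi$ and apply Lemma \ref{lem:ker} with $\ell=\ep$. This gives $G\lesssim|\ln\ep|(y+\ep)$. By \eqref{eq:Duh}, $y(t)\le C\ep+\Gamma\int_0^t(t-s)^{2/5}G\,ds$, and the mean difference of velocities is at most $\ep+\int_0^tG$. Lemma \ref{lem:Vol} with $\Lambda=|\ln\ep|$ gives the first bound.

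For the second, a smooth cutoff at radius $\ell$ splits $K$ into a part with $L^1$ norm $O(\ell)$ and a part with Lipschitz constant $O(\ell^{-3})$. Choose $\ell=\cW_1(f(t),f'(t))^{1/4}$.
\end{proof}

\section{The Two-Point Motion}\label{sec:two}
\subsection{A Hardy Inequality}
By \eqref{eq:ND}, homogeneity, and compactness, there are $\gamma\in(0,1)$ and $c>0$ such that
\begin{equation}\label{eq:gam}
\tr\sa(u)-(2+\gamma)\,e\cdot\sa(u)e\ge c|u|^2\qquad\forall\,u\in\R^3,\ |e|=1.
\end{equation}
Condition \eqref{eq:ND} also forces the smallest eigenvalue to be positive, so $\sa(u)\sim|u|^2I$. Define $\psi(r)\coloneqq\ln(1+|r|^{-\gamma})$.

\begin{lemma}\label{lem:Hardy}
Let $\sigma>0$. Let $r,u$ be continuous adapted processes, defined before a stopping time $\tau$, with $dr=u\,dt+\sigma\,dB\,u$ and deterministic $r_0\ne0$. Set $\cH_t\coloneqq\int_0^t|u|^2|r|^{-2}\one_{|r|\le1}\,ds$. There are $c,C>0$, depending only on the $\sM_k$, such that for all $T,\lambda>0$,
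\[
\P\Big(\sup_{t<\tau\wedge T}\big(\psi(r_t)+c\sigma^2\cH_t\big)>\psi(r_0)+CT\sigma^{-2}+\lambda\Big)\le e^{-c\lambda}.
\]
\end{lemma}
\begin{proof}
Let $\beta=(1+|r|^\gamma)^{-1}$ and $\hat r=r/|r|$. By concavity of the logarithm,
\begin{equation}\label{eq:dpsi}
\nabla\psi=-\gamma\beta\frac{\hat r}{|r|},\qquad\nabla^2\psi\le\frac{\gamma\beta}{|r|^2}\big((2+\gamma)\hat r\otimes\hat r-I\big).
\end{equation}
Put $Q=\sigma^2\beta|u|^2|r|^{-2}$. Before $r$ reaches zero, It\^o's formula, \eqref{eq:gam}, and Young's inequality give
\[
d\psi(r)\le\Big(\gamma\beta\frac{|u|}{|r|}-4c\,Q\Big)dt+d\cM\le\big(C\sigma^{-2}-3c\,Q\big)dt+d\cM,\qquad d\langle\cM\rangle\le CQ\,dt,
\]
for a suitable $c>0$. Apply \eqref{eq:exp} with $\vartheta=2c/C$, and note that $\beta\ge1/2$ when $|r|\le1$. This proves the estimate up to the hitting time of zero. Since $\psi(r)\to\infty$ as $r\to0$, the estimate shows that zero is almost surely not reached.
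\end{proof}

\subsection{Proof of Theorem \ref{thm:GWP}}
For (i), the equation for the $w_i$ has a unique solution as long as the positions stay apart. Apply Lemma \ref{lem:Hardy} to each pair, with $\tau$ the maximal time of existence. Almost surely, the distances are bounded below on $[0,\tau\wedge T)$. The forces are then bounded, so $\tau>T$.

For (ii), we use velocity moments, as in Lions and Perthame \cite{LiP}. Let $f$ be the maximal solution. Let $\cH(z,z')$ be the integral in Lemma \ref{lem:Hardy}, up to time $T^*\wedge T$, for the pair $(r,u)=Z_t(z)-Z_t(z')$. The lemma gives
\[
\E\,\cH(z,z')^9\lesssim\big(1+\psi(x-x')\big)^9,
\]
and the right-hand side is integrable against $f^0(z)f^0(z')$.

We bound the force by $C\int|r|^{-2}f^0(z')\,dz'$. The region $|r|\ge1$ contributes $O(1)$. So does the region $|r|,|u|\le1$, because $f(t)\le\|f^0\|_{L^\infty}$. In the remaining region, $|r|^{-2}\le|u|^2|r|^{-2}$. Therefore
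\[
\sup_{t<T^*\wedge T}|V_t(z)-v|\lesssim T+\int\cH(z,z')f^0(z')\,dz'.
\]
By Jensen's inequality and Fubini's theorem, $\sup_{t<T^*\wedge T}\int|v|^9f(t)\,dz$ is almost surely finite.

Splitting the velocity integral at the optimal radius gives $\rho_f\lesssim(\int|v|^9f\,dv)^{1/4}$, so $\rho_f$ is bounded in $L^4$. As $K\in L^{4/3}+L^\infty$, the field $E_f$ is bounded on $[0,T^*\wedge T)$. Hence so is the velocity support, and $T^*>T$ by Lemma \ref{lem:loc}. \qed

\section{Key Propositions}\label{sec:key}
The first proposition is deterministic. Notice that it assumes nothing about the size of the $m_{ij}$.

\begin{prop}[Short-range forces]\label{prop:short}
Let $\eta>0$, and let $(w_i)$ be a family of at most $n$ absolutely continuous curves $[0,\tau]\to\R^6$. Suppose that, almost everywhere,
\[
\dot w_i=b_i+\sum_{j\ne i}m_{ij},\qquad m_{ij}=-m_{ji},\qquad m_{ij}=0\ \text{ if }|w_i-w_j|>\eta,
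\]
and $|b_i-b_j|\le L(|w_i-w_j|+n\eta)$, where the $b_i$ and $L$ are integrable. Then, for all $i$ and $s,t\in[0,\tau]$,
\[
\Big|w_i(t)-w_i(s)-\int_s^tb_i\Big|\le2n\eta+32\,n^{5/2}\eta\int_0^\tau L.
\]
\end{prop}

For the second, we work in the setting of Theorem \ref{thm:main}, with $N$ large. Fix constants $\Gamma\ge1$ and $P>C_0+1$, on which implicit constants may now depend. From here on, $A_t=tI+\sigma_NB_t$, and $w_i$ is defined from $z_i$ by \eqref{eq:w}. We use the parameters
\begin{equation}\label{eq:par}
\Lambda=\ln N,\quad h=N^{-1/6+\kappa},\quad\delta=N^{-1/6+2\kappa},\quad\ell=N^{-1/4},\quad n=\lceil N^{7\kappa}\rceil,\quad\eta=\ell/n.
\end{equation}

Let $\nu$ be the uniform probability measure on the closed ball of radius $h$ in $\R^6$. By \eqref{eq:adm}, the density $g^0\coloneqq\mu_N^0\ast\nu$ is bounded uniformly in $N$. Let $g$ be the global solution issued from $g^0$, given by Theorem \ref{thm:GWP} with strength $\sigma_N$. For $|\zeta|\le h$, let $\bar z_{i,\zeta}=(\bar x_{i,\zeta},\bar v_{i,\zeta})$ be its characteristic starting from $z_i^0+\zeta$.

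Join $i$ and $j$ if $|z_i^0-z_j^0|\le h/n$, and call the connected components \emph{clusters}. Each cluster has fewer than $n$ elements. Indeed, $n$ connected points would lie in a ball of radius $h$, and such a ball contains at most $C_0N^{6\kappa}<n$ points.

Let $\tau$ be the first time at which one of the following conditions fails, or $\tau=T$ if they hold throughout $[0,T]$:
\begin{enumerate}[(a)]
\item $\sup_{i,\zeta}|z_i-\bar z_{i,\zeta}|<\delta$;
\item $|w_i-w_j|>\eta$ whenever $i$ and $j$ belong to different clusters;
\item $\sup_{i,\zeta}|\bar v_{i,\zeta}|<P$.
\end{enumerate}
The conditions hold initially, and $\tau$ is a stopping time. Finally, define
\begin{equation}\label{eq:L}
L_i\coloneqq\frac1N\sum_{j:\,|w_i-w_j|>\eta}k_\ell(x_i-x_j).
\end{equation}

\begin{prop}[Time-averaged Lipschitz bound]\label{prop:occ}
For large $N$, there is an event $\Omega_N$ with $\P(\Omega_N)\ge1-N^{-2}$ such that, on $\Omega_N\cap\{[A]\le\Gamma\}$,
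\[
\int_JL_i\,dt\lesssim\Lambda|J|+1\qquad\text{for every $i$ and every interval }J\subset[0,\tau].
\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:short}}
For a configuration $w=(w_i)$, let $\Theta(w)$ be the unique minimizer of
\begin{equation}\label{eq:prox}
p\mapsto\frac12\sum_i|p_i-w_i|^2+\eta\sum_{i<j}|p_i-p_j|.
\end{equation}
As the proximal map of a convex function, $\Theta$ is $1$-Lipschitz in the Euclidean norm. We have $p=\Theta(w)$ if and only if there are vectors $q_{ij}=-q_{ji}$, with $q_{ij}$ in the subdifferential of $|\cdot|$ at $p_i-p_j$, such that
\begin{equation}\label{eq:opt}
w_i=p_i+\eta\sum_{j\ne i}q_{ij}.
\end{equation}
In particular, $|p_i-w_i|\le n\eta$. It therefore suffices to show that $p(t)=\Theta(w(t))$ satisfies $|\dot p_i-b_i|\le32n^{5/2}\eta L$ almost everywhere.

\begin{description}[leftmargin=*]
\item[Removal of the $m_{ij}$]
If $p_i\ne p_j$, then $q_{ij}$ is the unit vector along $p_i-p_j$. By monotonicity of the subdifferential,
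\[
(w_i-w_j)\cdot q_{ij}=|p_i-p_j|+2\eta+\eta\sum_{l\ne i,j}(q_{il}-q_{jl})\cdot q_{ij}>2\eta.
\]
So $|w_i-w_j|\le2\eta$ implies $p_i=p_j$. Now add a vector to $w_i$ and subtract it from $w_j$. On the subspace $\{p_i=p_j\}$, this changes \eqref{eq:prox} by a constant. Hence it does not change $\Theta(w)$, provided that $|w_i-w_j|\le2\eta$ both before and after.

Consider a time at which $w$ and $p$ are differentiable and the hypotheses hold. Applying this invariance successively to each pair with $m_{ij}\ne0$, we obtain $\Theta(w+s\dot w)=\Theta(w+sb)$ for small $s>0$. Since $\Theta$ is Lipschitz,
\begin{equation}\label{eq:pdot}
\dot p=\lim_{s\downarrow0}s^{-1}\big(\Theta(w+sb)-p\big).
\end{equation}

\item[Estimate for the limit]
Group the indices into the connected components of the relation $|p_i-p_j|\le\eta$. Choose a representative of each group, and let $\bar b_i$ be the value of $b$ at the representative of the group of $i$. Within a group $|w_i-w_j|\le3n\eta$, so $|b_i-\bar b_i|\le4n\eta L$. For $i,j$ in different groups, $|p_i-p_j|>\eta$, and hence
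\[
|\bar b_i-\bar b_j|\le L\big(|p_i-p_j|+11n\eta\big)\le12nL|p_i-p_j|.
\]
Let $q'_{ij}=q_{ij}$ within a group. Otherwise, let $q_{ij}'$ be the unit vector along $p_i-p_j+s(\bar b_i-\bar b_j)$. For small $s$, we have $|q'_{ij}-q_{ij}|\le24snL$. By \eqref{eq:opt}, $p+s\bar b=\Theta(w')$, where
\[
w_i'=w_i+s\bar b_i+\eta\sum_{j\ne i}(q'_{ij}-q_{ij}),\qquad|w_i'-w_i-sb_i|\le28sn^2\eta L.
\]
Thus $|\Theta(w+sb)-p-s\bar b|\le28sn^{5/2}\eta L$ in the Euclidean norm. Together with \eqref{eq:pdot} and the bound on $b_i-\bar b_i$, this proves the proposition. \qed
\end{description}

\subsection{Proof of Proposition \ref{prop:occ}}
It is enough to prove that $\int_JL_i\lesssim\Lambda\delta$ for the windows $J=[s,s+\delta]\cap[0,\tau]$ with $s\in\delta\N_0$. Indeed, an interval of length $l$ meets at most $l/\delta+2$ windows. Fix $i$ and $s$, and write $r_j=x_i-x_j$ and $u_j=v_i-v_j$.

We first collect some bounds. Apply Lemma \ref{lem:Hardy} to every pair, with $\lambda=\Lambda^2$. By \eqref{eq:adm} and $\sigma_N\ge N^{-\kappa}$, outside an event of probability $N^2e^{-c\Lambda^2}$ all pairs satisfy
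\begin{equation}\label{eq:pair}
\sup_{t\le T}\ln\frac1{|r_j|}\lesssim N^{2\kappa},\qquad\int_0^T\frac{|u_j|^2}{|r_j|^2}\one_{|r_j|\le1}\,dt\lesssim N^{4\kappa}.
\end{equation}
For $t\le\tau$, the mass of $g(t)$ associated with particle $j$ lies within distance $\delta$ of $z_j$. Since $g$ is bounded and has bounded velocity support,
\begin{equation}\label{eq:count}
\frac1N\#\{j:|r_j|\le R,\ |u_j|\le R'\}\lesssim R^3\min\{R',1\}^3\qquad\forall\,R,R'\ge\delta.
\end{equation}
Summing over dyadic shells, we deduce that for any fixed $C$,
\begin{equation}\label{eq:sums}
\frac1N\sum_{|r_j|\ge\delta}k_\ell(r_j)\lesssim\Lambda,\qquad\frac1N\sum_{|r_j|\le C\delta}1\lesssim\delta^3,\qquad\frac1N\sum_{|r_j|\le C\delta,\ |u_j|\ge\delta}\frac1{|u_j|^2}\lesssim\delta^3.
\end{equation}
Moreover $E_g$ is bounded on $[0,\tau]$, by (c) and \eqref{eq:conv}. Applying \eqref{eq:Duh} to the characteristics of $g$ and using (a), we obtain for $t\in J$
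\begin{equation}\label{eq:var}
|u_j(t)-u_j(s)|\lesssim\delta,\qquad|r_j(t)-r_j(s)|\lesssim\delta+[A]\,\delta^{2/5}\big(|u_j(s)|+\delta\big).
\end{equation}

The first bound in \eqref{eq:sums} disposes of the terms of $L_i$ with $|r_j|\ge\delta$. For the others, put $U\coloneqq N^{3\kappa}\delta$. Call $j\ne i$ \emph{slow} if $|u_j(s)|\le U$, and \emph{fast} otherwise.

\begin{description}[leftmargin=*]
\item[Estimate for the slow indices]
Assume $[A]\le\Gamma$ and \eqref{eq:pair}. Since $\delta^{2/5}U\le\delta$, \eqref{eq:var} shows that a slow index with $|r_j(t)|\le\delta$ for some $t\in J$ has $|r_j(s)|\lesssim\delta$. By \eqref{eq:count}, there are $O(N\delta^3U^3)$ such indices. Whenever $j$ appears in \eqref{eq:L}, we have $|r_j|^2+|u_j|^2\gtrsim\eta^2$, and so
\[
k_\ell(r_j)\le\frac1{\ell|r_j|^2}\lesssim\frac1{\ell\eta^2}\Big(1+\frac{|u_j|^2}{|r_j|^2}\Big).
\]
By \eqref{eq:pair}, the contribution of these terms to $\int_JL_i$ is at most a constant times
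\[
\delta^3U^3\ell^{-1}\eta^{-2}N^{4\kappa}\lesssim\delta N^{-1/12+37\kappa}\le\delta.
\]

\item[Estimate for the fast indices]
We freeze the diffusion matrix at time $s$. Put
\[
\mathsf R_j=|u_j(s)|\,\sa(u_j(s))^{-1/2},\qquad y_j=\mathsf R_jr_j,\qquad\omega_j=\big(\sigma_N|u_j(s)|\big)^{-2}.
\]
The matrices $\mathsf R_j^{\pm1}$ are bounded, so $|y_j|\sim|r_j|$. By the first bound in \eqref{eq:var}, on $J$ we have $|u_j|\sim|u_j(s)|$, and the matrix of quadratic covariations of $y_j$ is
\begin{equation}\label{eq:qv}
d\langle y_j\rangle=\omega_j^{-1}\big(I+O(N^{-3\kappa})\big)dt.
\end{equation}
With $\alpha=1-1/\Lambda$, define
\[
\Psi(y)\coloneqq\frac1\ell\ln\Big(1+\frac{\ell^\alpha}{|y|^\alpha}\Big).
\]
Since $a^\alpha\sim a$ for $\ell\le a\le1$, we have $\ell^{\alpha-1}(\ell^\alpha+|y|^\alpha)^{-1}\sim(\ell+|y|)^{-1}$ for $|y|\le1$. We compute as in \eqref{eq:dpsi}, noting that $(2+\alpha)\hat y\otimes\hat y-I$ has trace $-1/\Lambda$. For $|y|\le1$ and large $N$, this gives
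\begin{equation}\label{eq:dPsi}
|\nabla\Psi(y)|\lesssim|y|k_\ell(y),\qquad\big(I+O(N^{-3\kappa})\big):\nabla^2\Psi(y)\le-\frac c\Lambda k_\ell(y).
\end{equation}

Let $\chi\in C_c^\infty(\R^3;[0,1])$ equal one on a ball so large that $\chi_j\coloneqq\chi(y_j/\delta)=1$ whenever $|r_j|\le\delta$. Let $\Phi(y)=\chi(y/\delta)\Psi(y)$. Write $k_j=k_\ell(r_j)$, and let $\one_j$ be the indicator of $|r_j|\le C\delta$, with $C$ large enough to cover the support of $\chi_j$. Where the cutoff is differentiated, $|y_j|\sim\delta$, $\Psi\lesssim\delta^{-1}$, and $|\nabla\Psi|\lesssim\delta^{-2}$. Hence
\[
|\nabla\Phi(y_j)|\lesssim|r_j|k_j\one_j,\qquad k_j\one_j\le\chi_jk_j+C\delta^{-3}\one_j.
\]
The drift of $y_j$ is $\mathsf R_ju_j$. Its contribution to $d(\omega_j\Phi(y_j))$ is bounded by a constant times
\[
\omega_j|u_j||r_j|k_j\one_j\lesssim\frac\delta{\sigma_N^2U}k_j\one_j\le N^{-\kappa}k_j\one_j.
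\]
As $N^{-\kappa}\ll1/\Lambda$, It\^o's formula with \eqref{eq:qv} and \eqref{eq:dPsi} yields
\[
d\big(\omega_j\Phi(y_j)\big)\le\Big(-\frac c\Lambda\chi_jk_j+C\delta^{-3}\one_j\Big)dt+\omega_j\sigma_N\nabla\Phi(y_j)\cdot\mathsf R_j\,dB\,u_j.
\]
Sum over the fast indices, divide by $N$, and set $G=\frac1N\sum_{\rm fast}\chi_jk_j$. Using $\Phi\ge0$ and \eqref{eq:sums}, we get
\begin{equation}\label{eq:Ito}
\frac c\Lambda\int_JG\,dt\le\frac1N\sum_{\rm fast}\omega_j\Phi(y_j(s))+C\delta+\cM,
\end{equation}
where $\cM$ is the terminal value of the averaged stochastic integral over $J$.

By \eqref{eq:sums}, throughout $J$,
\[
\frac1{N\ell}\sum_{\rm fast}\omega_j\one_j\lesssim\frac{N^{2\kappa}\delta^3}\ell=\delta N^{-1/12+6\kappa}\eqqcolon\delta'.
\]
On the event \eqref{eq:pair}, we have $\Phi(y_j(s))\lesssim\ell^{-1}N^{2\kappa}\one_j$. The first term on the right of \eqref{eq:Ito} is thus $O(N^{2\kappa}\delta')$, which is at most $\delta$.

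The noise is common, so we expect no cancellation among the stochastic integrals, and we need none. By Cauchy--Schwarz and $|r_j|^2k_j\le1/\ell$,
\[
\frac{d\langle\cM\rangle}{dt}\lesssim\Big(\frac1N\sum_{\rm fast}\omega_j^{1/2}|r_j|k_j\one_j\Big)^2\le\Big(\frac1N\sum_{\rm fast}k_j\one_j\Big)\Big(\frac1{N\ell}\sum_{\rm fast}\omega_j\one_j\Big)\lesssim\delta'(G+1).
\]
This bound holds on $J$ with a deterministic constant, as it uses only (a) and (c). Apply \eqref{eq:exp} with $\vartheta$ a small multiple of $(\Lambda\delta')^{-1}$ and with $\lambda=\Lambda^2/\vartheta\le\delta$. Outside an event of probability $e^{-\Lambda^2}$,
\[
\cM\le\frac c{2\Lambda}\int_J(G+1)\,dt+\delta.
\]
Inserting this in \eqref{eq:Ito} gives $\int_JG\lesssim\Lambda\delta$, which bounds the contribution of the fast indices.
\end{description}

Let $\Omega_N$ be the event on which \eqref{eq:pair} and all these martingale bounds hold. There are $O(N/\delta)$ choices of $(i,s)$, so $\P(\Omega_N)\ge1-N^{-2}$ for large $N$. \qed

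\section{Proof of Main Results}\label{sec:MR}
\subsection{Proof of Theorem \ref{thm:main}}
For an integer $\Gamma$, let $\mathcal G_\Gamma$ be the event on which each of the following is at most $\Gamma$:
\begin{itemize}
\item the seminorms $[B]$ and $[tI+\sigma_NB]$, for all $N$;
\item $\sup_{t\le T}\|E_f(t)\|_{L^\infty}$ and the radius of the velocity support of $f$ on $[0,T]$.
\end{itemize}
The union of these events has probability one. Fix $\Gamma$, and take $P=C_0+2+T(\Gamma+1)$ in Section \ref{sec:key}. By the Borel--Cantelli lemma, it suffices to prove \eqref{eq:main} on $\mathcal G_\Gamma\cap\Omega_N$ for large $N$. On this event $A$ is bounded, so $|w_i-w_j|\sim|z_i-z_j|$. We show that (a), (b), and (c) hold with room to spare on $[0,\tau]$.

We begin by removing the short-range forces. Let
\[
F_i\coloneqq\frac1N\sum_{l:\,|w_i-w_l|>\eta}K(x_i-x_l).
\]
We claim that
\begin{equation}\label{eq:Lip}
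|F_i-F_j|\lesssim(L_i+L_j)\big(|x_i-x_j|+\ell\big).
\end{equation}
For an index $l$ appearing in both sums, use the second bound in \eqref{eq:ker}. If $l$ appears only in $F_i$, then $|x_j-x_l|\lesssim\eta$, so $|x_i-x_l|\lesssim|x_i-x_j|+\ell$, and the first bound in \eqref{eq:ker} applies. The remaining case is symmetric.

By (b), for $t<\tau$ the forces omitted from $F_i$ act only within clusters. They are antisymmetric because $K$ is odd. We may therefore apply Proposition \ref{prop:short} to each cluster, with $b_i=(-AF_i,F_i)$. Since $n\eta=\ell$, \eqref{eq:Lip} allows us to take for $L$ a constant times the sum of the $L_j$ over the cluster. Proposition \ref{prop:occ} gives $\int_0^\tau L\lesssim n\Lambda$, and so
\[
\Big|w_i(t)-w_i(s)-\int_s^t(-AF_i,F_i)\Big|\lesssim n^{5/2}\Lambda\ell\lesssim\varepsilon\coloneqq N^{-1/4+18\kappa}.
\]
Consequently, \emph{each $z_i$ satisfies \eqref{eq:Duh} with the force $F_i$, up to an error $O(\varepsilon)$, for all $s,t\in[0,\tau]$.} Below we write $\mathcal A\coloneqq e^{\Lambda^{4/5}}=N^{o(1)}$.

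\begin{description}[leftmargin=*]
\item[Improvement of (a)]
Let $D=\sup_{i,\zeta}|x_i-\bar x_{i,\zeta}|$. We have
\[
E_g(\bar x_{i,\zeta})=\frac1N\sum_{j=1}^N\int K(\bar x_{i,\zeta}-\bar x_{j,\zeta'})\,d\nu(\zeta').
\]
If $|w_i-w_j|>\eta$, compare the $j$th term with $K(x_i-x_j)$ using the second bound in \eqref{eq:ker}. Otherwise $|\bar x_{i,\zeta}-\bar x_{j,\zeta'}|\lesssim D+\ell$, and we use the first bound. With \eqref{eq:conv}, this gives
\[
|F_i-E_g(\bar x_{i,\zeta})|\lesssim\big(L_i+\|k_\ell\ast\rho_g\|_{L^\infty}\big)(D+\ell)\lesssim(L_i+\Lambda)(D+\ell).
\]
Apply Lemma \ref{lem:Vol} to the family indexed by $(i,\zeta)$, with $b=Ch$. Its hypotheses follow from \eqref{eq:Duh}, Proposition \ref{prop:occ}, and $\ell,\varepsilon\le h$. We obtain
\begin{equation}\label{eq:close}
\sup_{i,\zeta}|z_i(t)-\bar z_{i,\zeta}(t)|\lesssim\mathcal Ah\ll\delta\qquad\forall\,t\le\tau.
\end{equation}

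\item[Improvement of (b)]
Let $i$ and $j$ belong to different clusters, and let $t\le\tau$. Apply Lemma \ref{lem:Vol} to $z_i-z_j$ backward from time $t$, using \eqref{eq:Lip} and Proposition \ref{prop:occ}. It gives
\[
h/n<|z_i^0-z_j^0|\lesssim\mathcal A\big(|z_i(t)-z_j(t)|+\varepsilon\big).
\]
Here $h/n\sim N^{-1/6-6\kappa}$, which is much larger than $\mathcal A\varepsilon$ because $24\kappa<1/12$. Hence $|w_i(t)-w_j(t)|\gtrsim h/(n\mathcal A)\gg\eta$.

\item[Improvement of (c)]
We have $\cW_1(g^0,f^0)\le\ep_N$, and the paths driving $g$ and $f$ differ by $O(\ep_N)$. Lemma \ref{lem:stab} gives
\begin{equation}\label{eq:gf}
\sup_{t\le\tau}\cW_1(g(t),f(t))\le\ep_N^{1-o(1)},
\end{equation}
and it shows that $\|E_g\|_{L^\infty}\le\Gamma+1$ on $[0,\tau]$ for large $N$. Thus $|\bar v_{i,\zeta}|\le C_0+1+T(\Gamma+1)=P-1$.
\end{description}

By continuity, $\tau=T$. Estimate \eqref{eq:close} gives $\cW_1(\mu_N(t),g(t))\lesssim\mathcal Ah=h^{1-o(1)}\le\ep_N^{1-o(1)}$ on $[0,T]$. Adding \eqref{eq:gf} proves \eqref{eq:main}. \qed

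\subsection{Proof of Corollary \ref{cor:iid}}
Fix $\kappa<\min\{\varepsilon,10^{-3}\}$. Choose $O(h_N^{-6})$ balls of radius $2h_N$ such that every ball of radius $h_N$ meeting $\supp f^0$ lies in one of them. Each contains $O(N^{6\kappa})$ of the first $N$ samples on average. By Chernoff's inequality, the density bound in \eqref{eq:adm}, with $C_0$ large, fails with probability at most $CNe^{-cN^{6\kappa}}$. The separation bound fails with probability at most $CN^2e^{-3N^\kappa}$.

The concentration inequality of Fournier and Guillin \cite[Theorem 2]{FG}, for a compactly supported law on $\R^6$, states that $\P(\cW_1(\mu_N^0,f^0)>a)\le Ce^{-cNa^6}$ for $0<a\le1$. Take $a=h_N$. All these probabilities are summable. Almost surely, then, the data are admissible and $\ep_N\le2h_N$ for large $N$. Apply Theorem \ref{thm:main} conditionally on the data, with $\theta$ close to one. \qed

\appendix
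\section{Failure without noise}\label{app}
We prove Proposition \ref{prop:fail} by arranging the particles in pairs that are about to collide. Let $\mathcal Q=e_1+[0,1]^3$, and let $f^0$ be the uniform probability density on $[0,1]^3\times(\mathcal Q\cup-\mathcal Q)$.

Consider the Kepler problem $R''=2K(R)$. No $u\in\mathcal Q$ is parallel to $e_3$. By Rutherford's formula, there is an impact vector $\beta(u)\perp u$, nonzero and continuous in $u\in\mathcal Q$, for which the incoming velocity $2u$ is scattered into $2|u|e_3$. For $S>0$, let $R_{u,S}$ be the solution with $R(0)=\beta(u)-2Su$ and $R'(0)=2u$. As $S\to\infty$, its energy, angular momentum, and Runge--Lenz vector converge to those of the scattering orbit, and its closest approach occurs at time $S+o(S)$. Therefore
\begin{equation}\label{eq:scat}
R_{u,S}'(2S)\xrightarrow[S\to\infty]{}2|u|e_3\qquad\text{uniformly in }u\in\mathcal Q.
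\end{equation}

Let $N=2q^6$ with $q\in\N$. For $a,b\in\{0,\ldots,q-1\}^3$, put $y_{ab}=a/q+b/q^2$ and $u_b=e_1+b/q$. Place two particles at the phase-space points
\[
\Big(y_{ab}\pm\frac{\beta(u_b)-2Su_b}{2N},\ \pm u_b\Big).
\]
The centers $y_{ab}$ fill a cubic lattice of spacing $q^{-2}\sim N^{-1/3}$. As long as each particle stays within $q^{-2}/4$ of its center, the force exerted on it by the other pairs is $O(1)$. After multiplying lengths and times by $N$, the relative position in each pair solves $R''=2K(R)+O(1/N)$, and the center of mass has acceleration $O(1/N)$. For fixed $S$, the velocities at time $2S/N$ are thus $\pm\frac12R'_{u_b,S}(2S)+o(1)$ as $N\to\infty$, uniformly in $a,b$.

Now let $S=S_N\to\infty$ so slowly that this remains true and $S_N\le\ln N$. Put $t_N=2S_N/N$. Initially each particle lies within $O(1/q)$ of the point $(a/q,\pm u_b)$, and all distances in position are at least $1/N$. Since $h_N\gg1/q$, the data are admissible, and $\mu_N^0\to f^0$ in $\cW_1$. The interactions within pairs contribute $O(1/S_N)$ to the energy. The rest of the energy consists of convergent Riemann sums, so the total energy converges to that of $f^0$.

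By \eqref{eq:scat}, $\int|v\cdot e_1|\,d\mu_N(t_N)\to0$. On the other hand,
\[
\int|v\cdot e_1|\,f(t_N)\,dz\to\int|v\cdot e_1|\,f^0\,dz\ge1.
\]
The function $|v\cdot e_1|$ is $1$-Lipschitz, which completes the proof. \qed

\end{document}
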